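\documentclass[11pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat\section{}{}{0pt}{\Large\scshape\filcenter\thesection{} - }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
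\newcommand{\ee}{\varepsilon}
\newcommand{\sym}{{\mathrm s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\supp}{supp}

\title{Blow-up of the $N$-player Nash system in monotone Mean Field Games with superquadratic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Nash system of an $N$-player stochastic differential game with nondegenerate noise, in which each player controls the drift of her own state and the Hamiltonian behaves like $|p|^q$. This system is known to be globally solvable when $q\le2$, and the corresponding Mean Field Game is well posed for every $q>1$ under a monotonicity assumption. We prove that for every $q>2$, every $N\ge2$ and in every dimension, smooth data can make the gradient of the solution blow up in finite time. We then construct a single monotone Mean Field Game which has a unique solution, although none of its $N$-player games has a Nash equilibrium in bounded closed-loop strategies. For $q=3$, an example without running coupling is given in closed form.
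\end{abstract}

\section{Introduction}

Mean Field Games (MFG for short) were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe the Nash equilibria of differential games with many players. In the basic second-order model, the state of player $i\in\{1,\dots,N\}$ satisfies
\begin{equation}\label{eq:SDE}
dX^i_t=\alpha^i_t\,dt+\sqrt{2\nu}\,dB^i_t\qquad\text{in }\RR^d,
\end{equation}
where $\nu>0$ and the $B^i$ are independent Brownian motions. She observes all the states, and chooses $\alpha^i$ so as to minimize
\begin{equation}\label{eq:cost}
J^i(\alpha)=\EE\Big[\int_0^T\big(L(\alpha^i_t)+f^i(t,X_t)\big)dt+g^i(X_T)\Big].
\end{equation}
With $H(p)=\sup_\alpha\{-p\cdot\alpha-L(\alpha)\}$, the value functions at equilibrium should solve the Nash system
\begin{equation}\label{eq:Nash}
\left\{\begin{aligned}
&-\partial_tu^i-\nu\sum_{j=1}^N\Delta_ju^i+H(D_iu^i)+\sum_{j\ne i}H_p(D_ju^j)\cdot D_ju^i=f^i
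&&\text{in }(0,T)\times\RR^{Nd},\\
&u^i(T,\cdot)=g^i&&\text{in }\RR^{Nd}.
\end{aligned}\right.
\end{equation}
When $f^i$ and $g^i$ are functions $f$ and $g$ of the state of player $i$ and of the empirical measure, letting $N\to\infty$ leads formally to the MFG system
\begin{equation}\label{eq:MFG}
\left\{\begin{aligned}
&-\partial_tu-\nu\Delta u+H(\nabla_xu)=f(t,x,m(t))&&\text{in }(0,T)\times\RR^d,\\
&\partial_tm-\nu\Delta m-\divo\big(H_p(\nabla_xu)m\big)=0&&\text{in }(0,T)\times\RR^d,\\
&u(T,x)=g(x,m(T)),\qquad m(0)=m_0&&\text{in }\RR^d.
\end{aligned}\right.
\end{equation}

Kobeissi \cite{Kob} proved existence and uniqueness under monotonicity for \eqref{eq:MFG}, and for its extension to Mean Field Games of Controls, when $H$ behaves like $|p|^q$ with any exponent $q\in(1,\infty)$. The existence theory for \eqref{eq:Nash}, on which the quantitative derivations of \eqref{eq:MFG} from closed-loop equilibria rely, stops at $q=2$. One may ask whether this restriction is technical. For a single equation it is: whatever the growth of $H$, the maximum principle gives $|Du|\le\|Dg\|_\infty+T\|Df\|_\infty$.

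We show that it cannot be removed as soon as there are two players. For every $q>2$, solutions of \eqref{eq:Nash} with smooth data may blow up. Neither monotonicity nor a large number of players prevents this: within the assumptions of \cite{Kob}, there is a game for which \eqref{eq:MFG} is well posed and \eqref{eq:Nash} has no solution for any $N\ge2$.

The singularity comes from a contest between two players who want to move the same quantity $y$ in opposite directions. The first one pushes hard where $y>0$ and gives up where $y<0$, and the second one does the reverse. These behaviours are joined across a layer of width $\lambda$, in which the controls have size $1/\lambda$. The state needs a time of order $\lambda^2$ to leave the layer, which costs $\lambda^{2-q'}$, where $q'=q/(q-1)$. If $q>2$ this cost vanishes with $\lambda$, so that bounded stakes can make the layer collapse.

\subsection*{Related works}

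The solvability of \eqref{eq:Nash} with bounded controls goes back to Friedman \cite{Fri}. Hamiltonians with quadratic growth were treated by Bensoussan and Frehse \cite{BF84,BF02}. Their structure conditions were extended by Xing and \v Zitkovi\'c \cite{XZ} and by Jackson \cite{Jac}. Costs which are coupled through the controls are studied in \cite{BBF12,BBF15}, again with quadratic growth.

The literature on the limit $N\to\infty$ has similar restrictions. The Hamiltonian is globally Lipschitz continuous in the work of Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL}, and the set of controls is compact in that of Lacker \cite{Lac}. For games of controls, Jackson and M\'esz\'aros \cite{JM25,JM26} obtain the convergence of the equilibria and the solvability of the Nash system and of the master equation, for smooth data and Hamiltonians with bounded second derivatives.

Much less is known beyond quadratic growth. Scalar superquadratic backward equations are studied in \cite{DHB}. Systems are solvable for short times, and globally under additional structure, see \cite{KLT}. The counterexamples that we know of concern other situations: quadratic systems without the structure of \eqref{eq:Nash} \cite{CDY,FR}, games without noise \cite{BS}, and scalar equations with a Dirichlet condition, whose gradient blows up on the boundary \cite{Sou,PS}. To our knowledge, no blow-up was known for \eqref{eq:Nash} with $\nu>0$.

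Several ideas are borrowed. The contest is a tug of war in the sense of Harris and Vickers \cite{HV}. Describing gradient blow-up by a concentrating family of steady states is classical for the scalar Dirichlet problem, see \cite{PS}. Absorbing the error of an approximate solution in the source term is used in fluid mechanics, for instance in \cite{CM}, and we sum our corrections as in Borel's lemma. The explicit example is in the spirit of the singular solutions of the complex Burgers equation found by Pol\'a\v cik and \v Sver\'ak \cite{PoS}.

\subsection*{Organization of the paper}

Section \ref{sec:ass} contains the notations, the assumptions and the main results. Section \ref{sec:app} deals with two cases which can be treated directly: a race with a cubic Hamiltonian, and smooth couplings with many players. The profile of the layer is found in Section \ref{sec:prof}. It is turned into a singular solution in Section \ref{sec:sing}. The general blow-up results are proved in Section \ref{sec:main}.

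\section{Assumptions}\label{sec:ass}

\subsection{Notations}

The parameters $d\ge1$, $\nu>0$ and $T>0$ are arbitrary. We write $\bx=(x^1,\dots,x^N)\in\RR^{Nd}$. The gradient in $x^j$ is $D_j$, and $D$ and $\Delta$ are the full gradient and Laplacian. The space $C_b^\infty$ consists of the bounded smooth functions whose derivatives of every order are bounded. We set
\[
\cH^i(Du)=H(D_iu^i)+\sum_{j\ne i}H_p(D_ju^j)\cdot D_ju^i,
\qquad
\cE(u)=-\partial_tu-\nu\Delta u+\cH(Du),
\]
so that the equations in \eqref{eq:Nash} read $\cE^i(u)=f^i$.

For a permutation $\pi$, let $\bx_\pi=(x^{\pi(1)},\dots,x^{\pi(N)})$. A family $(\phi^i)_{i\le N}$ is \emph{symmetric} if $\phi^i(\bx_\pi)=\phi^{\pi(i)}(\bx)$ for all $i$ and $\pi$. The operator $\cE$ commutes with this relabelling of the players.

The set $\cP(\RR^d)$ of probability measures carries the topology of weak convergence. A \emph{coupling} is a function $\phi(x,m)$ on $\RR^d\times\cP(\RR^d)$, which may also depend on $t$. It is \emph{cylindrical} if it is a smooth function of $t$, of $x$ and of finitely many integrals $\int\varphi\,dm$ with $\varphi\in C_c^\infty(\RR^d)$. Its \emph{$N$-trace} is the symmetric family
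\[
\phi^i(\bx)=\phi(x^i,m_\bx),\qquad m_\bx=\frac1N\sum_{j=1}^N\delta_{x^j}.
\]
As in \cite{Lac}, the $N$-player game associated with two couplings $f$ and $g$ is the one whose data $(f^i,g^i)$ are their $N$-traces.

\begin{definition}\label{def:sol}
A solution to \eqref{eq:Nash} on a time interval $I$ with $\max I=T$ is a classical solution $u$ such that $Du$ and $u/(1+|\bx|)$ are bounded on $[t,T]\times\RR^{Nd}$ for every $t\in I$. The system blows up at time $t_*\in[0,T)$ if it has a solution on $(t_*,T]$ for which $D_1u^1$ is unbounded.

A bounded closed-loop strategy is a bounded, progressively measurable, $\RR^d$-valued process on the canonical space $C^0([0,T];\RR^{Nd})$. Fix a compactly supported law for $X_0$, or more generally one with a finite second moment. For strategies $\alpha=(\alpha^1,\dots,\alpha^N)$, let $\PP^\alpha$ be the law of the weak solution to \eqref{eq:SDE} given by Girsanov's theorem, and compute $J^i(\alpha)$ under $\PP^\alpha$. We say that $\alpha$ is a Nash equilibrium if no player can lower her cost by switching to another such strategy.
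\end{definition}

Strategies may depend on the whole past of the states, and no bound on the controls is fixed in advance.

\subsection{Hypothesis}

The assumptions involve two exponents, $q>2$ and $q_1\in[1,q-1)$.
\begin{enumerate}[label=\textbf{H\arabic*}]
\item\label{H1} $H\in C^\infty(\RR^d)$ is strictly convex, $H(0)=0$ and $H_p(0)=0$.
\item\label{H2} For every $k\ge0$, $\big|D^k\big(H(p)-|p|^q/q\big)\big|\le C_k|p|^{q_1-k}$ for $|p|\ge1$.
\end{enumerate}
The model is $H(p)=\frac1q\big((1+|p|^2)^{q/2}-1\big)$, with any $q>2$. The Lagrangian $L(\alpha)=\sup_p\{-p\cdot\alpha-H(p)\}$ is $C^1$ and strictly convex, and it behaves like $|\alpha|^{q'}$ at infinity.

The couplings that we construct will have the following properties.
\begin{enumerate}[label=\textbf{C\arabic*}]
\item\label{C1} $f$ and $g$ are continuous and bounded, and so are their derivatives of every order in $x$.
\item\label{C2} For every $N$, their $N$-traces belong to $C_b^\infty$.
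\item\label{C3} They are monotone: for $\phi=g$ and $\phi=f(t,\cdot,\cdot)$, and all $m^1,m^2\in\cP(\RR^d)$,
\[
\int_{\RR^d}\big(\phi(x,m^1)-\phi(x,m^2)\big)\,d(m^1-m^2)(x)\ge0 .
\]
\end{enumerate}
Such data satisfy assumptions \textbf{A1}--\textbf{A6} and \textbf{U} of \cite{Kob}, provided that $m_0$ has a bounded H\"older continuous density and a finite second moment. By the existence and uniqueness theorems of \cite{Kob} for a drift equal to the control, system \eqref{eq:MFG} then has exactly one solution.

\subsection{Main results}

The first theorem concerns a given number of players.

\begin{theorem}\label{thm:fixed}
Assume \ref{H1}--\ref{H2}, and let $N\ge2$ and $t_*\in(0,T)$. There is a symmetric family $f^i\in C_c^\infty([0,T]\times\RR^{Nd})$ such that \eqref{eq:Nash} with $g^i=0$ blows up at time $t_*$. The solution is continuous on $[t_*,T]\times\RR^{Nd}$, and smooth there except at finitely many points of $\{t=t_*\}$. System \eqref{eq:Nash} has no solution on $[0,T]$, and the game has no Nash equilibrium in bounded closed-loop strategies.
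\end{theorem}

If $|H|+|H_p|^2\le C(1+|p|^2)$, system \eqref{eq:Nash} falls within the global existence theory of \cite{BF02,XZ}. Hence $q=2$ is the exact threshold, for every $N\ge2$ and every $d$.

The second theorem produces blow-up for all values of $N$ at once, in a monotone game.

\begin{theorem}\label{thm:all}
Assume \ref{H1}--\ref{H2}, and let $\cN\subset\{2,3,\dots\}$. There are couplings $f$ and $g$ satisfying \ref{C1}--\ref{C3} such that, for every $N\in\cN$, the $N$-player system \eqref{eq:Nash} blows up at some time $t_N\in(0,T)$. If $\cN$ is finite, $f$ and $g$ are cylindrical.

In particular, there is a monotone game for which \eqref{eq:MFG} has a unique solution whereas, for every $N\ge2$, system \eqref{eq:Nash} has no solution on $[0,T]$ and the $N$-player game has no Nash equilibrium in bounded closed-loop strategies.
\end{theorem}

In these two theorems the running cost is produced by the construction. For the cubic Hamiltonian no running coupling is needed, and there is a formula.

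\begin{theorem}\label{thm:cubic}
Let $N=2$, $d=1$, $H(p)=|p|^3/3$ and $t_*\in[0,T)$. Set
\[
w(t,y)=\sqrt{\frac{3\nu}2}\,\Big(-y-\nu(t-t_*)+\sum_{n\ge1}\binom{2n}{n}\frac{e^{-n\nu(t-t_*)}}{n\,4^n}\,(\cos ny-\sin ny)\Big).
\]
Then $u^1=w(t,x^1-x^2)$ and $u^2=w(t,x^2-x^1)$ solve \eqref{eq:Nash} on $(t_*,T]$ with $f^i=0$. The terminal costs are analytic and Lipschitz continuous, and they form the trace of a coupling which is monotone on measures with a finite first moment. On $\{x^1=x^2\}$ both controls are equivalent to $\frac3{2(t-t_*)}$ as $t\downarrow t_*$, so the system blows up at time $t_*$.
\end{theorem}

When $\cN$ is infinite, the couplings of Theorem \ref{thm:all} are only claimed to be continuous in $m$, which is all that \cite{Kob} requires. The next proposition shows that some loss of smoothness is unavoidable.

\begin{proposition}\label{prop:large}
Assume \ref{H1} and \ref{C2}. Suppose that for every $N$ there are functions $v^i\in C^{1,2}([0,T]\times\RR^{Nd})$, bounded together with their derivatives, such that $v^i(T)=g^i$ and
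\begin{equation}\label{eq:proj}
|\cE^i(v)-f^i|\le\frac CN,\qquad |D_iv^i|\le C,\qquad |D_jv^i|\le\frac CN\quad(j\ne i),
\end{equation}
with $C$ independent of $N$. Then \eqref{eq:Nash} has a solution on $[0,T]$ for all large $N$.
\end{proposition}

The bounds \eqref{eq:proj} hold for the traces of a smooth solution of the master equation with bounded derivatives, see \cite{CDLL} and \cite[Section 6.3]{CD}.

Theorems \ref{thm:fixed} and \ref{thm:all} rest on the following lemma.

\begin{lemma}\label{lem:sing}
Assume \ref{H1}--\ref{H2}, and let $N\ge2$ and $\rho,\eta>0$. There are $t_0>0$ and a continuous map $u^\sharp:[0,t_0]\times\RR^{Nd}\to\RR^N$, with compact support in $[0,t_0]\times B(0,\rho)$, such that $|u^\sharp|\le\eta$ and:
\begin{enumerate}[(i)]
\item $u^\sharp$ is $C^\infty$, up to $t=0$, away from the point $(0,0)$;
\item $\cE(u^\sharp)$ extends to a $C^\infty$ function on $[0,t_0]\times\RR^{Nd}$ which vanishes on $\{t=0\}$;
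\item $|D_1u^{\sharp,1}(t,0)|=c\exp\big(\frac1{(q-1)t}\big)+O(1)$ as $t\downarrow0$, with $c>0$.
\end{enumerate}
\end{lemma}

\begin{remark}
\begin{enumerate}[i)]
\item The proofs of Theorems \ref{thm:fixed} and \ref{thm:all} apply without change on the torus.
\item The Lagrangian does not depend on the law of the controls. The obstruction is therefore present in the simplest subclass of the games of \cite{Kob}.
\item Theorem \ref{thm:all} uses the fact that $m_\bx$ includes the player herself. Theorems \ref{thm:fixed} and \ref{thm:cubic} do not depend on this convention.
\item We make no claim about equilibria with unbounded controls, nor about the stability of the blow-up under perturbations of the data.
\end{enumerate}
\end{remark}

\subsection*{General outline}

\begin{enumerate}[label=\textbf{\Roman*}]
\item For the pure power Hamiltonian, we find a steady state of the two-player system which depends on one variable and whose gradient decays at both ends (Lemma \ref{lem:prof}). A single Hamilton--Jacobi equation has no such solution apart from the constants.
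\item We let this profile concentrate, and correct it until the error is smooth:
\begin{enumerate}[label=\textbf{II.\alph*}]
\item the linearized system is solved outwards from the layer (Lemma \ref{lem:lin});
\item the corrections are iterated and summed, which proves Lemma \ref{lem:sing}.
\end{enumerate}
\item We insert one singularity for each $N$ in a monotone game:
\begin{enumerate}[label=\textbf{III.\alph*}]
\item a singularity can be added to a given game by a uniformly small change of the data (Lemma \ref{lem:glue});
\item such a change is realized by a small monotone coupling (Lemma \ref{lem:mono});
\item these couplings are summed over $N$.
\end{enumerate}
\end{enumerate}

\subsection{Properties of the Nash system}

In the two lemmas below, unless stated otherwise, $H$ is only assumed to be $C^2$, strictly convex and superlinear, the $f^i$ are bounded and the $g^i$ are Lipschitz continuous. The first lemma is standard.

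\begin{lemma}\label{lem:local}
System \eqref{eq:Nash} has at most one solution on a given interval. Assume moreover \ref{H1}, and let the data be in $C_b^\infty$ with $\|f^i\|_\infty+\|g^i\|_{C^1}\le M$ for all $i$. Then there is $\delta_0>0$, depending on the data only through $M$, such that \eqref{eq:Nash} has a $C_b^\infty$ solution on $[T-\delta_0,T]$ with $\|u^i(t)\|_{C^1}\le M+1$. It can be continued as long as its gradient remains bounded.
\end{lemma}

\begin{proof}
The map $\cH$ is locally Lipschitz continuous, and the heat semigroup satisfies, in any dimension,
\begin{equation}\label{eq:heat}
\|De^{s\nu\Delta}\phi\|_\infty\le(2\nu s)^{-1/2}\|\phi\|_\infty .
\end{equation}
Hence Duhamel's formula defines a contraction on short time intervals, whose length depends only on the bounds on the $f^i$ and on the gradient. This gives existence, uniqueness and continuation. Smoothness follows from parabolic regularity.
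\end{proof}

\begin{lemma}\label{lem:noeq}
If \eqref{eq:Nash} blows up at time $t_*\in[0,T)$, then it has no solution on $[0,T]$, and the game has no Nash equilibrium in bounded closed-loop strategies.
\end{lemma}

\begin{proof}
The first claim follows from uniqueness. Suppose that $\alpha$ is an equilibrium, and let $Y^i_t$ be the conditional expectation under $\PP^\alpha$ of the cost that player $i$ has still to pay at time $t$. The martingale representation property is preserved by Girsanov's transformation. Hence there are square integrable processes $Z^{ij}$ such that
\[
dY^i_t=-\big(L(\alpha^i_t)+f^i(t,X_t)\big)dt+\sum_jZ^{ij}_t\cdot(dX^j_t-\alpha^j_tdt),\qquad Y^i_T=g^i(X_T).
\]
If player $i$ switches to $\beta$, her cost therefore changes by
\[
\EE^{(\beta,\alpha^{-i})}\int_0^T\big(L(\beta_t)+\beta_t\cdot Z^{ii}_t-L(\alpha^i_t)-\alpha^i_t\cdot Z^{ii}_t\big)dt .
\]
Take for $\beta_t$ the minimizer of $a\mapsto L(a)+a\cdot Z^{ii}_t$ over $|a|\le\|\alpha^i\|_\infty+1$. The two laws are equivalent, so $\alpha^i=\beta$ almost everywhere. The minimum is thus interior. It follows that $Z^{ii}=-L_\alpha(\alpha^i)$ is bounded and that $\alpha^i=-H_p(Z^{ii})$.

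Let $u$ be the solution on $(t_*,T]$. Set $\bar Y^i_t=u^i(t,X_t)$, $\bar Z^{ij}_t=D_ju^i(t,X_t)$ and $\bar\alpha^j=-H_p(\bar Z^{jj})$. By It\^o's formula, the drift of $\bar Y^i-Y^i$ under $\PP^\alpha$ is
\[
L(\alpha^i)-L(\bar\alpha^i)+\sum_j(\alpha^j-\bar\alpha^j)\cdot\bar Z^{ij}.
\]
On $[t_1,T]$ with $t_1>t_*$, it is bounded by $C|Z-\bar Z|$. It\^o's formula for $|Y-\bar Y|^2$ and Gronwall's lemma give $Z=\bar Z$ on this interval. So $D_1u^1(t,X_t)$ is essentially bounded on $(t_*,T)$. Since $X_t$ has full support and $D_1u^1$ is continuous, $D_1u^1$ is bounded, a contradiction.
\end{proof}

\section{Two particular cases}\label{sec:app}

\subsection{A race between two firms: proof of Theorem \ref{thm:cubic}}

Two firms with technology levels $x^1$ and $x^2$ pay $\frac23|\alpha|^{3/2}$ for their effort, and are rewarded at time $T$ according to their lead. We look for functions $u^1,u^2$ of $t$ and $y=x^1-x^2$ such that $P=-\partial_yu^1$ and $Q=\partial_yu^2$ are positive. System \eqref{eq:Nash} with $f^i=0$ becomes
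\[
-\partial_tu^1-2\nu\partial_y^2u^1+\tfrac13P^3-PQ^2=0,\qquad
-\partial_tu^2-2\nu\partial_y^2u^2+\tfrac13Q^3-P^2Q=0 .
\]
Up to their signs, the nonlinear terms are the real and imaginary parts of $\frac13(P+iQ)^3$. The system is thus equivalent to a single equation for $W=-u^1+iu^2$:
\begin{equation}\label{eq:complex}
\partial_tW+2\nu\partial_y^2W+\tfrac13(\partial_yW)^3=0 .
\end{equation}

On the half-plane $\operatorname{Im}z<0$, the function $1-e^{-iz}$ has a positive real part. Therefore
\[
\Phi(z)=\sqrt{3\nu}\,e^{i\pi/4}(1-e^{-iz})^{-1/2}=\sqrt{3\nu}\,e^{i\pi/4}\sum_{n\ge0}c_ne^{-inz},\qquad c_n=\binom{2n}n4^{-n},
\]
is holomorphic, and its real and imaginary parts are positive. It satisfies
\[
2\nu\Phi'+\tfrac13\Phi^3=\Phi\,\frac{-i\nu e^{-iz}+i\nu}{1-e^{-iz}}=i\nu\Phi .
\]
Consider the primitive $\sqrt{3\nu}\,e^{i\pi/4}\big(z+i\sum_{n\ge1}\frac{c_n}ne^{-inz}\big)$ of $\Phi$, and let $W(t,y)$ be its value at $z=y-i\nu(t-t_*)$, for $t>t_*$. Then $\partial_yW=\Phi$ and $\partial_tW=-i\nu\Phi$, so \eqref{eq:complex} holds. Separating real and imaginary parts gives $u^1=w(t,y)$ and $u^2=w(t,-y)$.

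The controls of the two firms are $P^2$ and $Q^2$. At $y=0$ both are equal to
\[
\frac{3\nu}{2\,(1-e^{-\nu(t-t_*)})},
\]
which gives the stated blow-up.

The terminal costs form the $2$-trace of $g(x,m)=2\int w(T,x-x')\,dm(x')-w(T,0)$. The odd part and the constant part of $w(T,\cdot)$ do not contribute to the integral in \ref{C3}. The remaining part is a cosine series with positive coefficients, so $g$ is monotone. If each player is left out of the empirical measure, the same argument applies to $g(x,m)=\int w(T,x-x')\,dm(x')$. \qed

\begin{remark}
When $T-t_*$ is large, these terminal costs are, up to a constant, an exponentially small perturbation of the linear costs $\mp\sqrt{3\nu/2}\,(x^1-x^2)$. For the linear costs, the game has an equilibrium with constant controls on every horizon.
\end{remark}

\subsection{Smooth couplings and many players: proof of Proposition \ref{prop:large}}

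Let $u$ be a solution on $[t_0,T]$. Set $w=u-v$ and $M=\max_i\|Dw^i\|_\infty$, and suppose that $M\le1$. We prove that $M\le CN^{-1/2}$, with $C$ independent of $N$ and $t_0$. Since $w(T)=0$, a continuity argument and Lemma \ref{lem:local} then give the result.

Let $b^j=-H_p(D_ju^j)$ and $\mathcal G=\partial_t+\nu\Delta+b\cdot D$. Subtracting the equations and using \eqref{eq:proj}, we find
\begin{equation}\label{eq:Gw}
|\mathcal Gw^i|\le C\Big(\frac1N+|D_iw^i|+\frac1N\sum_j|D_jw^j|\Big).
\end{equation}
We first argue as in \cite{CDLL}. Along the diffusion generated by $\mathcal G$, started from any point, It\^o's formula and Young's inequality yield
\[
\EE|w^i_s|^2+\frac{3\nu}2\EE\int_s^T|Dw^i|^2\le\frac C{N^2}+C\,\EE\int_s^T|w^i|^2+\frac\nu{2N}\sum_j\EE\int_s^T|Dw^j|^2 .
\]
We apply Gronwall's lemma first to the average over $i$ and then to each $i$. This gives $\|w^i\|_\infty\le C/N$.

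Next, $|b|\le C\sqrt N$, so \eqref{eq:Gw} implies $|\partial_tw^i+\nu\Delta w^i|\le C(N^{-1}+\sqrt NM)$. We use Duhamel's formula on $[t,\min(t+s,T)]$ together with \eqref{eq:heat}, and obtain
\[
M\le\frac C{N\sqrt s}+C\sqrt s\,\big(N^{-1}+\sqrt NM\big).
\]
The choice $s=c/N$, with $c$ small, ends the proof. \qed

\section{The stationary profile}\label{sec:prof}

From now on we assume \ref{H1}--\ref{H2}, and we set
\[
\kappa=\frac1{q-1}\in(0,1),\qquad\gamma=1-\kappa,\qquad\sigma=1-\kappa q_1\in(0,\gamma].
\]
We write $\la s\ra=(1+|s|^2)^{1/2}$, and $a\asymp b$ if $a/b$ is bounded above and below by positive constants. A smooth function $\phi$ is a \emph{symbol of order $\mu$} if $|D^k\phi(s)|\le C_k\la s\ra^{\mu-k}$ for all $k$.

Let $e\in\RR^d$ be a unit vector. Suppose that $u^1$ and $u^2$ depend only on $s=e\cdot(x^1+x^2)$, with derivatives $-P<0$ and $Q>0$. For the Hamiltonian $|p|^q/q$, the stationary two-player system without running coupling is
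\begin{equation}\label{eq:ODE}
-2\nu P'=\tfrac1qP^q-Q^{q-1}P,\qquad 2\nu Q'=\tfrac1qQ^q-P^{q-1}Q .
\end{equation}

\begin{lemma}\label{lem:prof}
System \eqref{eq:ODE} has a positive solution on $\RR$, with $Q(s)=P(-s)$, such that:
\begin{enumerate}[(i)]
\item for $s\ge0$, $P\ge Q$, $P\asymp\la s\ra^{-\kappa}$ and $Q\asymp\la s\ra^{-1-\kappa}$;
\item $|P^{(k)}|\le C_k\la s\ra^{-k}P$ and $|Q^{(k)}|\le C_k\la s\ra^{-k}Q$ on $\RR$, for all $k$;
\item $\int_\RR(P^{q-2}Q+Q^{q-2}P)\,ds<\infty$;
\item if $U(s)=\int_0^s(-P,Q)$, then $\gamma U-sU'$ is a symbol of order $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $P=(2\nu q'A)^\kappa$, $Q=(2\nu q'B)^\kappa$ turns \eqref{eq:ODE} into
\begin{equation}\label{eq:LV}
A'=A(qB-A),\qquad B'=B(B-qA).
\end{equation}
Let $R$ be the solution of
\[
R''=\frac{q-1}2R^{-q},\qquad R(0)=1,\quad R'(0)=0.
\]
It satisfies $R'^2=1-R^{1-q}$. So $R$ is global, even and convex, $|R'|<1$ and $R\asymp\la s\ra$. We set
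\[
A=\frac{1+R'}{2R},\qquad B=\frac{1-R'}{2R}.
\]
Since $R''=(q-1)(1-R'^2)/(2R)$, we have
\[
\frac{A'}A=\frac{(q-1)(1-R')-2R'}{2R}=qB-A.
\]
The second equation in \eqref{eq:LV} follows from $B(s)=A(-s)$.

For $s\ge0$ we have $A\ge B$, $A\asymp\la s\ra^{-1}$ and $B=R^{-q}/(2+2R')\asymp\la s\ra^{-q}$. This proves (i), since $q\kappa=1+\kappa$. By \eqref{eq:LV} and induction, $P^{(k)}/P$, $Q^{(k)}/Q$, $A^{(k)}/A$ and $B^{(k)}/B$ are homogeneous polynomials of degree $k$ in $(A,B)$. This proves (ii). For $s\ge0$, (i) gives $P^{q-2}Q\asymp\la s\ra^{-2}$ and $Q^{q-2}P\asymp\la s\ra^{1-q}$. As $q>2$, (iii) follows by symmetry.

For (iv), it is enough by symmetry to consider the first component. Its derivative is $\kappa P+sP'$, and we show that this is a symbol of order $-1-\kappa$, hence integrable. For $s\le0$ this follows from (i) and (ii). For $s\ge0$, using $A+B=1/R$, we write
\[
\kappa P+sP'=\kappa P\big(1+s(qB-A)\big)=\kappa P\Big(\frac{R-s}R+(q+1)sB\Big).
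\]
On $s\ge0$, the function $(R-s)'=-2RB$ is a symbol of order $1-q<-1$, so $R-s$ is a symbol of order $0$. The last bracket is therefore a symbol of order $-1$.
\end{proof}

\section{The singular solution and the proof of Lemma \ref{lem:sing}}\label{sec:sing}

We take $u^k=0$ for $k\ge3$. By \ref{H1}, these players use the control $0$ and $\cE^k(u)=0$. We may therefore regard $u$ and $\cE(u)$ as $\RR^2$-valued, and let $Du$ stand for $(D_ju^i)_{i,j\in\{1,2\}}$.

Let $y=e\cdot(x^1+x^2)$, and let $\xi\in\RR^{Nd-1}$ be orthonormal coordinates of the orthogonal projection of $\bx$ on $\{y=0\}$. Then $\Delta=2\partial_y^2+\Delta_\xi$, and $D_j-e\,\partial_y$ involves only derivatives in $\xi$, for $j=1,2$. We work in
\[
\Omega=\big\{0<t<\tfrac12,\ |\xi|<\tfrac12,\ |y|<\tfrac12\big\},
\]
where we define the width of the layer and a regularized distance to it,
\[
\lambda=\exp\Big(-\frac1{t+|\xi|^2}\Big),\qquad r=(y^2+\lambda^2)^{1/2}\in(0,1).
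\]
The function $r$ is nondecreasing in $t$. It extends continuously to $\overline\Omega$, where it vanishes only at the origin.

In this section, $\partial^\beta$ denotes a derivative in $(t,\xi)$. For a weight $\omega>0$, we write $\phi\in\cO(\omega)$ if $\phi$ is smooth in $\Omega$ and
\[
|\partial^\beta\partial_y^k\phi|\le C_{\beta,k,\ee}\,r^{-k-\ee}\,\omega\qquad\text{for all }\beta,\ k\text{ and }\ee>0.
\]
We set $\cS^n=\cO(r^n)$ and $\cS^\infty=\bigcap_n\cS^n$. The space $\cS^n$ is equipped with the increasing sequence of norms
\[
\|\phi\|_{n,j}=\max_{|\beta|+k\le j}\ \sup_\Omega\ r^{k-n+1/j}\,|\partial^\beta\partial^k_y\phi| .
\]
Clearly $\cS^n\cdot\cS^{n'}\subset\cS^{n+n'}$, $\partial^\beta\cS^n\subset\cS^n$ and $\partial_y\cS^n\subset\cS^{n-1}$. A function of $\cS^n$ extends smoothly to $\overline\Omega\setminus\{0\}$. A function of $\cS^\infty$ has bounded derivatives of every order, so it extends smoothly to $\overline\Omega$.

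\subsection{The first approximation}

With $U$ from Lemma \ref{lem:prof}, we set
\[
u_0=\lambda^\gamma U(y/\lambda),\qquad P_\lambda=\lambda^{-\kappa}P(y/\lambda),\qquad Q_\lambda=\lambda^{-\kappa}Q(y/\lambda).
\]
Thus $\partial_yu_0=(-P_\lambda,Q_\lambda)$ and $P_\lambda+Q_\lambda\le Cr^{-\kappa}$. We call $p_0$ the part of $Du_0$ which comes from $\partial_y$. Its entries are $-P_\lambda e$ for $i=1$ and $Q_\lambda e$ for $i=2$.

\begin{lemma}\label{lem:first}
\begin{enumerate}[(i)]
\item $u_0$ and $Du_0-p_0$ belong to $\cS^\gamma$.
\item When $w$ ranges over a bounded subset of $\cS^\sigma$, $D\cH(p_0+w)$ and $D^2\cH(p_0+w)$ remain bounded in $\cS^{-1}$.
\item $\cE(u_0)\in\cS^{\sigma-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{First step: derivatives of the profile.}
Let $\beta\ne0$. On functions of $(\lambda,y)$, the operator $\partial^\beta$ acts as a combination of the $(\lambda\partial_\lambda)^j$, $1\le j\le|\beta|$, with coefficients independent of $y$ and bounded by $C|\log\lambda|^{2|\beta|}$. We have $(\lambda\partial_\lambda)^ju_0=\lambda^\gamma V_j(y/\lambda)$, where $V_j=(\gamma-s\partial_s)^jU$ is a symbol of order $0$ by Lemma \ref{lem:prof}(iv). Hence
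\begin{equation}\label{eq:du0}
|\partial^\beta\partial_y^ku_0|\le C|\log\lambda|^{2|\beta|}\lambda^\gamma r^{-k}\qquad(\beta\ne0).
\end{equation}
Since $\lambda\le r$ and $U$ is a symbol of order $\gamma$, this proves (i).

We claim that, for all $\beta$, $k$ and $\ee\in(0,1)$,
\begin{equation}\label{eq:dP}
|\partial^\beta\partial_y^kP_\lambda|\le Cr^{-k-\ee}\big(P_\lambda+P_\lambda^{1-\ee}\big),
\end{equation}
and similarly for $Q_\lambda$. For $\beta=0$ this follows from Lemma \ref{lem:prof}(ii). For $\beta\ne0$, the same lemma and \eqref{eq:du0} bound the left-hand side by
\[
C|\log\lambda|^{2|\beta|}\,r^{-k}\min\big(P_\lambda,\lambda^\gamma/r\big).
\]
If $\lambda^\gamma\ge r^2$, the logarithmic factor is at most $Cr^{-\ee}$. Otherwise the minimum is at most $P_\lambda^{1-\ee}\lambda^{\ee\gamma/2}$, and the power of $\lambda$ absorbs the logarithm. This proves \eqref{eq:dP}.

\emph{Second step: the nonlinearity.}
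Functions of $\cS^\sigma$ are bounded. So, if $w\in\cS^\sigma$ is $\RR^d$-valued, then $p=-P_\lambda e+w$ satisfies $\la p\ra\asymp1+P_\lambda$, and $p\in\cO(1+P_\lambda)$ by \eqref{eq:dP}. By the chain rule, $S(p)\in\cO((1+P_\lambda)^\mu)$ for any symbol $S$ of order $\mu$. The same holds with $Q_\lambda e+w$ and $Q_\lambda$. Now $H$ is a symbol of order $q$. The entries of $D\cH$ and $D^2\cH$ are sums of terms of the forms
\[
DH(p),\qquad D^2H(p),\qquad D^2H(p)\,\tilde p,\qquad D^3H(p)\,\tilde p,
\]
where $p$ and $\tilde p$ are entries of the argument. As $q>2$, they all belong to $\cO((1+P_\lambda+Q_\lambda)^{q-1})\subset\cS^{-1}$. This proves (ii).

\emph{Third step: the error.}
We split
\[
\cE(u_0)=(-\partial_t-\nu\Delta_\xi)u_0+\big(\cH(Du_0)-\cH(p_0)\big)+\big(\cH(p_0)-2\nu\partial_y^2u_0\big).
\]
By (i) and (ii), the first two terms are in $\cS^{\gamma-1}$. Set $h(s)=H(se)$ and $\hat h(s)=h(s)-|s|^q/q$. By scaling, $(P_\lambda,Q_\lambda)$ solves \eqref{eq:ODE} in the variable $y$. The last term is therefore
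\[
\big(\hat h(-P_\lambda)-\hat h'(Q_\lambda)P_\lambda,\ \ \hat h(Q_\lambda)+\hat h'(-P_\lambda)Q_\lambda\big).
\]
For $|s|\ge1$, $\hat h$ satisfies the estimates of a symbol of order $q_1$. For $0<|s|\le1$, $\hat h$ and $\hat h'$ are bounded and their derivatives of order $j\ge1$ are $O(|s|^{1-j})$. We apply the chain rule and \eqref{eq:dP}, with $\ee$ small according to the order of the derivative. Since $q_1\ge1$, the last term belongs to $\cO((1+P_\lambda+Q_\lambda)^{q_1})\subset\cS^{\sigma-1}$.
\end{proof}

\subsection{The linearized system}

The leading part of the linearization of $\cE$ at $u_0$ is an ordinary differential operator:
\[
\cL v=-2\nu\partial_y^2v+\mathcal M\,\partial_yv,\qquad
\mathcal M=\begin{pmatrix}h'(-P_\lambda)+h'(Q_\lambda)&-h''(Q_\lambda)P_\lambda\\ h''(-P_\lambda)Q_\lambda&h'(-P_\lambda)+h'(Q_\lambda)\end{pmatrix}\in\cS^{-1}.
\]

\begin{lemma}\label{lem:lin}
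\begin{enumerate}[(i)]
\item If $n>-1$ and $\phi\in\cS^n$, there is $v\in\cS^{n+2}$ such that $\cL v=-\phi$.
\item If $u$ is smooth with $Du-p_0\in\cS^\sigma$, and if $v\in\cS^n$ with $n\ge1+\sigma$, then
\[
\cE(u+v)-\cE(u)-\cL v\in\cS^{n-2+\sigma}.
\]
In particular, $\cE(u+v)-\cE(u)\in\cS^{n-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \ref{H2}, we can write $\mathcal M=(Q_\lambda^{q-1}-P_\lambda^{q-1})I+\mathcal M_1$, where
\[
|\mathcal M_1|\le C\big(r^{\sigma-1}+P_\lambda^{q-2}Q_\lambda+Q_\lambda^{q-2}P_\lambda\big).
\]
The integral over $y\in\RR$ of the last two terms does not depend on $\lambda$, and it is finite by Lemma \ref{lem:prof}(iii). Thus $\int_{-1/2}^{1/2}|\mathcal M_1|\,dy\le C$, uniformly in $(t,\xi)$. The scalar part of $\mathcal M$ has no such bound, but it has the sign of $-y$ by Lemma \ref{lem:prof}(i). It only damps the solutions as $|y|$ increases. By Gronwall's lemma, the solution of $2\nu\partial_yw=\mathcal Mw+\psi$ with $w=0$ at $y=0$ satisfies, for any $\psi$,
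\begin{equation}\label{eq:gron}
|w|\le C\Big|\int_0^y|\psi|\,dy'\Big| .
\end{equation}
Note also that $|\int_0^yr^\mu dy'|\le C_\mu r^{\mu+1}$ for $\mu>-1$.

Take $\psi=\phi$. Then $\partial^\beta w$ vanishes at $y=0$ and solves the same system. Its source is $\partial^\beta\phi$, plus products of derivatives of $\mathcal M$ with lower order derivatives of $w$. By induction on $|\beta|$, this source is $O(r^{n-\ee})$ for every $\ee>0$, and \eqref{eq:gron} gives $|\partial^\beta w|\le Cr^{n+1-\ee}$. The derivatives in $y$ are then estimated from the equation. Hence $w\in\cS^{n+1}$, and $v=\int_0^yw\,dy'$ has the required properties.

(ii) The difference is equal to
\[
(-\partial_t-\nu\Delta_\xi)v+\big(D\cH(p_0)Dv-\mathcal M\partial_yv\big)+\int_0^1\big(D\cH(Du+\theta Dv)-D\cH(p_0)\big)Dv\,d\theta .
\]
The first term is in $\cS^n$. The second one involves only derivatives of $v$ in $\xi$, so it is in $\cS^{n-1}$. In the third one, $Dv\in\cS^{n-1}\subset\cS^\sigma$, and the bracket is bounded in $\cS^{\sigma-1}$ by Lemma \ref{lem:first}(ii).
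\end{proof}

\subsection{Summation and localization}

\begin{proof}[Proof of Lemma \ref{lem:sing}]
\emph{First step: corrections of every order.}
We construct $u_j=u_0+v_1+\dots+v_j$ such that
\[
v_j\in\cS^{1+j\sigma},\qquad\cE(u_j)\in\cS^{(j+1)\sigma-1}.
\]
For $j=0$, the second property is Lemma \ref{lem:first}(iii). Given $u_{j-1}$, Lemma \ref{lem:lin}(i) provides $v_j\in\cS^{1+j\sigma}$ with $\cL v_j=-\cE(u_{j-1})$. Since $Du_{j-1}-p_0\in\cS^\sigma$, Lemma \ref{lem:lin}(ii) gives the bound on $\cE(u_j)$.

\emph{Second step: Borel summation.}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We have $r^2=y^2+\lambda^2\in\cS^2$, hence $r\in\cS^1$ by the chain rule. Consequently $\chi(r/\delta)$ is bounded in $\cS^0$, uniformly in $\delta>0$. It is supported where $r\le2\delta$, so $\chi(r/\delta)v_j\to0$ in $\cS^{j\sigma}$ as $\delta\to0$. We choose $\delta_j\downarrow0$ such that $\|\chi(r/\delta_j)v_j\|_{j\sigma,j}\le2^{-j}$, and we set
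\[
u=u_0+\sum_{j\ge1}\chi(r/\delta_j)\,v_j .
\]
Each $(1-\chi(r/\delta_j))v_j$ belongs to $\cS^\infty$. Therefore $u-u_J\in\cS^{J\sigma}$ for every $J$. For large $J$, this gives $Du-p_0\in\cS^\sigma$ and, by Lemma \ref{lem:lin}(ii), $\cE(u)\in\cS^{J\sigma-2}$. Thus
\[
\cE(u)\in\cS^\infty .
\]
Since $u\in\cS^\gamma$, it is smooth on $\overline\Omega\setminus\{0\}$ and tends to $0$ at the origin. Moreover
\[
D_1u^1(t,0)=-P(0)\exp(\kappa/t)\,e+O(1).
\]

\emph{Third step: localization.}
Let $\zeta\in C_c^\infty(B(0,\rho);[0,1])$ be equal to $1$ near $0$. We take its support and $t_0$ so small that $u$ is defined and $|u|\le\eta/2$ on $[0,t_0]\times\supp\zeta$. The function $\phi=\cE(\zeta u)(0,\cdot)$ is smooth and supported in $\supp\zeta$. We set
\[
u^\sharp=\zeta u+t\phi .
\]
Near the origin, every derivative of $\phi$ is bounded by any power of $r(0,\cdot)$, and $r(0,\cdot)\le r(t,\cdot)$. So $t\phi$ satisfies the estimates of $\cS^\infty$ there. By Lemma \ref{lem:lin}(ii), whose proof is local, so does $\cE(u^\sharp)$. Hence $\cE(u^\sharp)$ is smooth on $[0,t_0]\times\RR^{Nd}$. At $t=0$ and $\bx\ne0$ it equals $\cE(\zeta u)-\phi=0$. After reducing $t_0$, we also have $|u^\sharp|\le\eta$.
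\end{proof}

\section{Blow-up and Non-existence Results}\label{sec:main}

Given $N\ge2$, we fix a point $\bz=(z^1,\dots,z^N)$ and $\rho>0$ such that the balls $B(z^k,7\rho)\subset\RR^d$ are disjoint. For $G:\RR^{Nd}\to\RR^N$ supported in $B(0,2\rho)$, we define a symmetric family $G^\sym$ by
\[
(G^\sym)^{\pi(k)}(\bx)=G^k(\bx_\pi-\bz)\qquad\text{if }|\bx_\pi-\bz|<2\rho .
\]
There is at most one such permutation $\pi$, and we set $G^\sym(\bx)=0$ if there is none. We also define
\[
K=\{\bx\in\RR^{Nd}:\ |\bx_\pi-\bz|<\rho\text{ for some }\pi\}.
\]
We shall use the fact that a smooth function on $[t_*,T]\times\RR^{Nd}$ with compact support extends smoothly to earlier times, without enlarging its support in space.

\subsection{Proof of Theorem \ref{thm:fixed}}

Let $u^\sharp$ be given by Lemma \ref{lem:sing}, with $t_0<T-t_*$. Let $\vartheta$ be a smooth function of time, equal to $1$ near $0$ and to $0$ beyond $t_0/2$. On $[t_*,T]$ we set $u(t)=\big((\vartheta u^\sharp)(t-t_*)\big)^\sym$ and $f^i=\cE^i(u)$. The family $(f^i)$ is smooth, symmetric and compactly supported, and we extend it to $[0,T]$ with the same properties. We have $u(T)=0$, and $D_1u^1(t,\bz)$ is unbounded as $t\downarrow t_*$. We conclude with Lemma \ref{lem:noeq}. \qed

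\subsection{Adding a singularity to a given game}

In the next lemma, $t_*$ and $G$ depend on the background data only through the bound $M$. This is what allows us to treat all values of $N$ together.

\begin{lemma}\label{lem:glue}
Let $M,\eta>0$. There are $t_*\in(0,T)$ and $G\in C_c^\infty(B(0,\rho);\RR^N)$, with $\|G\|_\infty\le\eta$, which have the following property. Let $(\bar f^i)$ and $(\bar g^i)$ be symmetric families in $C_b^\infty$ which vanish on $K$ and satisfy $\|\bar f^i\|_\infty+\|\bar g^i\|_{C^1}\le M$. Then there is $F\in C_c^\infty([0,T]\times B(0,\rho);\RR^N)$, with $\sup_t\|F(t)\|_{C^1}\le\eta$, such that \eqref{eq:Nash} with data $\bar f+F^\sym$ and $\bar g+G^\sym$ blows up at time $t_*$.
\end{lemma}

\begin{proof}
Let $u^\sharp$ and $t_0$ be given by Lemma \ref{lem:sing} with $\rho/2$ and $\eta$, and let $\delta_0<T$ be given by Lemma \ref{lem:local} with $M$. For $\delta<\min(t_0,\delta_0/2)$ to be chosen, we set
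\[
t_*=T-\delta,\qquad G=u^\sharp(\delta,\cdot).
\]
Fix $\zeta\in C_c^\infty(B(0,\rho))$ equal to $1$ on $B(0,\rho/2)$, and set $\tilde\zeta(\bx)=\sum_\pi\zeta(\bx_\pi-\bz)$.

Let $\bar u$ be the solution on $[T-\delta_0,T]$ with data $(\bar f,\bar g)$. It is symmetric by uniqueness. On $K$ we extend it by $0$ for $t>T$. The data vanish on $K$ and $\cH(0)=0$. So the extension solves $\cE(\bar u)=0$ in the sense of distributions in $(T-\delta_0,\infty)\times K$, and $\|\bar u^i(t)\|_{C^1}\le M+1$. By interior parabolic regularity, it is smooth, and its derivatives of each order are bounded on $[T-\delta_0/2,T]\times\supp\tilde\zeta$ by constants which depend on $(\bar f,\bar g)$ only through $M$. All these derivatives vanish at $t=T$. Each of them is therefore $O(\delta)$ on $[t_*,T]\times\supp\tilde\zeta$.

On $(t_*,T]$ we define
\[
u(t)=(1-\tilde\zeta)\,\bar u(t)+\big(u^\sharp(t-t_*)\big)^\sym .
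\]
The two terms have disjoint supports, and $u(T)=\bar g+G^\sym$. Outside $\supp\tilde\zeta$ we have $\cE(u)=\bar f$. Hence $\cE(u)=\bar f+F^\sym$, where, for $|X|<\rho$,
\[
F(t,X)=\cE\big((1-\tilde\zeta)\bar u\big)(t,\bz+X)+\cE(u^\sharp)(t-t_*,X).
\]
This function is smooth up to $t=t_*$, and it vanishes for $X\notin\supp\zeta$. By the previous paragraph and Lemma \ref{lem:sing}(ii), $\|F(t)\|_{C^1}\le C\delta$, where $C$ does not depend on $\delta$, $\bar f$ or $\bar g$. We choose $\delta$ such that $C\delta\le\eta/2$. We then extend $F$ smoothly to earlier times, and cut it off so close to $t_*$ that $\|F(t)\|_{C^1}\le\eta$ for all $t$. By Lemma \ref{lem:sing}(iii), $D_1u^1(t,\bz)$ is unbounded.
\end{proof}

\subsection{Monotone couplings with a prescribed trace}

The function $G$ of Lemma \ref{lem:glue} is small, but its gradient is very large. We realize it by means of a convex function of the measure with a sharp ridge. The $N$-point measures close to $m_\bz$ lie on the ridge, and the strong convexity across it compensates for the gradient of $G$.

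Let $\chi_k\in C_c^\infty(B(z^k,7\rho);[0,1])$ be equal to $1$ on $B(z^k,6\rho)$. For $m\in\cP(\RR^d)$ we define $w(m)\in\RR^N$ and $X(m)\in\RR^{Nd}$ by
\[
w^k(m)=N\int\chi_k\,dm-1,\qquad X^k(m)=N\int\chi_k(x)(x-z^k)\,dm(x).
\]
They take values in a bounded set. Fix $\theta\in C_c^\infty(\RR^N;[0,1])$, supported in the unit ball, with $\theta(0)=1$. For $G\in C_c^\infty(B(0,2\rho);\RR^N)$ and $0<\ee<\frac12$, we define the cylindrical coupling
\[
I_\ee G(x,m)=\theta\big(w(m)/\ee\big)\sum_{k=1}^N\chi_k(x)\,G^k(X(m)).
\]

\begin{lemma}\label{lem:mono}
The $N$-trace of $I_\ee G$ is $G^\sym$, and its $n$-trace is $0$ for $n<N$. Moreover, there are $c,\ee_0\in(0,\frac12)$ and cylindrical couplings $\Gamma_\ee$, $0<\ee\le\ee_0$, such that:
\begin{enumerate}[(i)]
\item $\Gamma_\ee(x,m)=0$ if $x\notin\bigcup_kB(z^k,7\rho)$, and $\Gamma_\ee$ and each of its derivatives in $x$ are bounded uniformly in $(m,\ee)$;
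\item for $n<N$, the $n$-trace of $\Gamma_\ee$ is bounded in every $C^j$, uniformly in $\ee$;
\item the $N$-trace of $\Gamma_\ee$ vanishes on $K$ and is bounded in $C^1$, uniformly in $\ee$;
\item if $\eta>0$, $\|G\|_\infty\le c\eta$ and $\|DG\|_\infty\le c\eta\,\ee^{-1/4}$, then $\eta\Gamma_\ee+I_\ee G$ is monotone.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{First step: the coordinates $(w,X)$ of empirical measures.}
If $m$ has fewer than $N$ atoms, one of the balls is empty, and $|w(m)|\ge1$. Now let $m=m_\bx$ with $\bx\in\RR^{Nd}$, and suppose that
\begin{equation}\label{eq:near}
|w(m)|<\tfrac12,\qquad|X(m)|<3\rho .
\end{equation}
Each ball $B(z^k,7\rho)$ then contains at least one point, hence exactly one, say $x^{\pi(k)}$. We have $\chi_k(x^{\pi(k)})>\frac12$, so $|x^{\pi(k)}-z^k|\le2|X^k(m)|<6\rho$. Therefore
\[
w(m)=0,\qquad X(m)=\bx_\pi-\bz .
\]
Conversely, these identities hold if $|\bx_\pi-\bz|<3\rho$. The statement on the traces of $I_\ee G$ follows.

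\emph{Second step: definition of $\Gamma_\ee$.}
With a smooth map $\Psi=(\Psi_w,\Psi_X)$ from $\RR^N\times\RR^{Nd}$ into itself, we associate the coupling
\[
[\Psi](x,m)=\sum_{k=1}^N\chi_k(x)\big(\Psi_w^k+(x-z^k)\cdot\Psi_X^k\big),
\]
where $\Psi$ is evaluated at $(w(m),X(m))$. The integral in \ref{C3} is then $1/N$ times the scalar product of the increment of $\Psi$ with that of $(w,X)$. So $[\Psi]$ is monotone whenever $\Psi$ is a monotone map.

Let $\psi\ge0$ be a smooth convex function on $\RR^{Nd}$ which vanishes exactly on $\{|X|\le2\rho\}$. The function
\[
\Phi_\ee(w,X)=\big(\ee^2+|w|^2+\psi(X)^4\big)^{1/2}+\tfrac12\sqrt\ee\,|X|^2
\]
is smooth. It is convex, because $\psi^2$ is convex and nonnegative. Let $\Theta\in C_c^\infty(B(0,2\rho);\RR^N)$ satisfy $\Theta^k(X)=|X^k|^2$ for $|X|\le\rho$. We set
\[
\Gamma_\ee=[\nabla\Phi_\ee]-\sqrt\ee\,I_\ee\Theta .
\]

\emph{Third step: the bounds.}
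On bounded sets, $\nabla\Phi_\ee$ is bounded uniformly in $\ee$, which gives (i). Where \eqref{eq:near} fails, $|w|^2+\psi^4$ is bounded away from $0$, so all the derivatives of $\Phi_\ee$ are bounded uniformly in $\ee$. This gives (ii), and the bound in (iii) at such configurations.

On the open set of configurations where \eqref{eq:near} holds, we have $w=0$. There,
\[
\nabla_w\Phi_\ee=0,\qquad\nabla_X\Phi_\ee=\nabla_X(\ee^2+\psi^4)^{1/2}+\sqrt\ee X .
\]
The first two derivatives of $s\mapsto(\ee^2+s^4)^{1/2}$ are bounded by $2|s|$ and by $6$, so the bound in (iii) holds there too. On $K$, the cost of player $\pi(k)$ is $\sqrt\ee|X^k|^2-\sqrt\ee\,\Theta^k(X)=0$.

\emph{Fourth step: monotonicity.}
We choose $c<\frac12$ such that $24c\|D\theta\|_\infty\le1$, and $\ee_0<\frac12$ such that $\sqrt{\ee_0}\|\Theta\|_{C^1}\le c$. Then $\tilde G=G-\eta\sqrt\ee\,\Theta$ satisfies $\|\tilde G\|_\infty\le2c\eta$ and $\|D\tilde G\|_\infty\le\eta\,\ee^{-1/4}$. We have
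\[
\eta\Gamma_\ee+I_\ee G=[\Psi],\qquad\Psi=\eta\nabla\Phi_\ee+\big(\theta(w/\ee)\tilde G(X),\,0\big).
\]
It suffices to check that the quadratic form of $D\Psi$ is nonnegative. Outside $\{|w|\le\ee,\ |X|<2\rho\}$, this follows from the convexity of $\Phi_\ee$. In this set we have $\psi=0$ and
\[
D^2_{ww}\Phi_\ee\ge\frac{\ee^2}{(\ee^2+|w|^2)^{3/2}}\,I\ge\frac1{3\ee}\,I .
\]
The value of the form at a vector $(w',X')$ is thus at least
\[
\eta\Big(\frac1{3\ee}-\frac1{12\ee}\Big)|w'|^2-\eta\,\ee^{-1/4}|w'||X'|+\eta\sqrt\ee\,|X'|^2
=\eta\Big(\frac{|w'|}{2\sqrt\ee}-\ee^{1/4}|X'|\Big)^2\ge0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

All sums below run over indices in $\cN$. We choose disjoint nonempty open sets $O_N\subset\RR^d$, and for each $N$ we choose $\bz$ and $\rho$ so that the balls $B(z^k,7\rho)$ lie in $O_N$. The objects of the two previous paragraphs now carry an index $N$. We look for
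\[
g=\sum_Ng_N,\quad g_N=\eta_N\Gamma_{N,\ee_N}+I_{N,\ee_N}G_N,
\qquad
f=\sum_Nf_N,\quad f_N(t)=\eta_N\Gamma_{N,\ee_N}+I_{N,\ee_N}F_N(t).
\]

\emph{First step: the amplitudes.}
By Lemma \ref{lem:mono}(i)--(iii), we can fix $\eta_N>0$ so small that the following bounds hold for every admissible $\ee$:
\begin{enumerate}[(a)]
\item $\sup_m\|(\eta_N\Gamma_{N,\ee}+I_{N,\ee}G)(\cdot,m)\|_{C^N}\le2^{-N}$ whenever $\|G\|_\infty\le\eta_N$;
\item for $n<N$, each component of the $n$-trace of $\eta_N\Gamma_{N,\ee}$ has a $C^N$ norm at most $2^{-N}$;
\item each component of the $N$-trace of $\eta_N\Gamma_{N,\ee}$ has a $C^1$ norm at most $2^{-N}$.
\end{enumerate}

\emph{Second step: the terminal coupling.}
Suppose that $g_n$ is defined for $n<N$. Let $M_N$ be $2$ plus the largest $C^1$ norm of a component of the $N$-trace of $\sum_{n<N}g_n$. Lemma \ref{lem:glue}, with $M=M_N$ and $\eta=c_N\eta_N$, provides a time $t_N$ and a function $G_N$. We then choose an admissible $\ee_N$ so small that $\|DG_N\|_\infty\le c_N\eta_N\ee_N^{-1/4}$. By Lemma \ref{lem:mono}(iv), $g_N$ is monotone. This induction defines $g$ and all the numbers $\ee_N$.

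\emph{Third step: the running coupling.}
We make a second induction. Suppose that $F_n$ is defined for $n<N$, with $\sup_t\|F_n(t)\|_{C^1}\le c_n\eta_n$. Let $\bar f$ and $\bar g$ be the $N$-traces of
\[
\sum_{n<N}f_n+\sum_{n\ge N}\eta_n\Gamma_{n,\ee_n}
\qquad\text{and}\qquad
\sum_{n<N}g_n+\sum_{n\ge N}\eta_n\Gamma_{n,\ee_n}.
\]
They are symmetric, and they belong to $C_b^\infty$ by (b). By (a)--(c), $\|\bar f^i\|_\infty+\|\bar g^i\|_{C^1}\le M_N$. They also vanish on $K_N$. Indeed, all the players are then in $O_N$, where the terms of index $n\ne N$ vanish, and the term of index $N$ vanishes by Lemma \ref{lem:mono}(iii).

Lemma \ref{lem:glue} therefore provides $F_N$, with $\sup_t\|F_N(t)\|_{C^1}\le c_N\eta_N$, such that \eqref{eq:Nash} with data
\begin{equation}\label{eq:data}
\bar f+F_N^\sym,\qquad\bar g+G_N^\sym
\end{equation}
blows up at time $t_N$. By Lemma \ref{lem:mono}(iv), $f_N(t)$ is monotone for every $t$.

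\emph{Fourth step: conclusion.}
By (a), the series defining $f$ and $g$ converge uniformly, together with their derivatives of every order in $x$. This gives \ref{C1} and \ref{C3}. For any number $N$ of players, the terms $I_{n,\ee_n}F_n$ and $I_{n,\ee_n}G_n$ with $n>N$ have a zero $N$-trace. Together with (b), this gives \ref{C2}. It also shows that, for $N\in\cN$, the $N$-traces of $f$ and $g$ are exactly the data \eqref{eq:data}. So the $N$-player system blows up at time $t_N$. If $\cN$ is finite, the sums are finite and the couplings are cylindrical.

The last assertion of the theorem follows by taking $\cN=\{2,3,\dots\}$ and applying Lemma \ref{lem:noeq} and the well-posedness result of \cite{Kob}. \qed

\end{document}
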